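\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,fullpage}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tits}{\angle_{Tits}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{fact}[prop]{Fact}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{Thm1}{Theorem 1}
\newtheorem*{Thm2}{Theorem 2}
\newtheorem*{Cor3}{Corollary 3}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\newtheorem*{ThmE}{Theorem E}

\begin{document}

\title{Recovering a Right-Angled Artin Group from Its Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
C. Croke and B. Kleiner showed that a CAT(0) group need not determine its visual boundary.
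We show that for almost all right-angled Artin groups the dependence runs the other way.
Let $A$ be a noncyclic right-angled Artin group with finite outer automorphism group, and let $X$
be the universal cover of its Salvetti complex, with arbitrary edge lengths. We prove that every
CAT(0) group with a boundary homeomorphic to $\partial X$ is quasi-isometric to $A$. We also prove
that, among these complexes, the homeomorphism type of $\partial X$ determines the defining graph
and, for almost every graph, all of the edge lengths up to a common factor. Each such group $A$
has continuum many boundaries.
\end{abstract}
\maketitle

\section{Introduction}

A group is \textit{CAT(0)} if it acts geometrically (properly and cocompactly by isometries) on
a proper CAT(0) space $X$. The visual boundary $\partial X$, with the cone topology, is then called
a \textit{boundary} of the group. Our reference for these notions is \cite{BH}.

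A word hyperbolic group has only one boundary up to homeomorphism. C. Croke and B. Kleiner
discovered a right-angled Artin group with two (\cite{CK}), and J. Wilson found uncountably many
for the same group (\cite{Wi}). C. Mooney extended the construction to a large family of amalgams
with high-dimensional boundaries (\cite{Mo}). In these examples the topology of the boundary
records an angle between two subspaces of a flat. Lengths are harder to see. They can be detected
by the action of the group on the boundary (\cite{CK2}), but Y. Qing showed that changing the
edge lengths of the right-angled Croke-Kleiner complex does not change the homeomorphism type
of its boundary (\cite{Qi}).

One may therefore ask how much a boundary knows about the space and the group it came from.
For hyperbolic groups the typical answer is very little, since the boundary of a random group is
the Menger curve (\cite{DGP}). There are positive results for particular compacta. K. Ruane
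identified the CAT(0) groups whose boundary is a circle or a suspended Cantor set (\cite{Ru}).
K. Chao and E. Swenson showed that the join of two Cantor sets, and its suspension, determine the
Tits metric (\cite{CS}). M. Kapovich and Kleiner built hyperbolic groups which account for every
homeomorphism of their boundaries (\cite{KaKl}).

In this article we answer the question for the standard boundaries of almost all right-angled Artin
groups. Let $\Gamma$ be a finite simplicial graph and $A_\Gamma$ its right-angled Artin group.
Given a positive function $\ell$ on the vertices of $\Gamma$, we build the Salvetti complex out of
Euclidean boxes, giving the edge labeled $v$ the length $\ell(v)$. Its universal cover
$X(\Gamma,\ell)$ is CAT(0). We call $\Gamma$ \textit{tight} if it has at least two vertices and
$\Out(A_\Gamma)$ is finite. Cycles of length at least five are tight. So is \textit{almost every}
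graph, in the sense that the proportion of tight graphs on $n$ vertices tends to $1$ (\cite{CF}).

Our first theorem says that the boundary determines the group.

\begin{Thm1}
Let $\Gamma$ be tight, and let $H$ be any group acting geometrically on a proper CAT(0) space $Y$.
If $\partial Y$ is homeomorphic to $\partial X(\Gamma,\ell)$, then $H$ is quasi-isometric to $A_\Gamma$.
\end{Thm1}

Nothing is assumed about the homeomorphism. By a theorem of J. Huang and Kleiner, it follows that
$H$ acts geometrically on a CAT(0) cube complex (\cite{HK}). Suppose also that $\Gamma$ has no
induced square and that no nontrivial automorphism of $\Gamma$ fixes a closed star pointwise. Then
it follows from \cite[Thm 1.2]{Hu2} that $H$ is \textit{commensurable} with $A_\Gamma$. This applies
to every cycle of length at least five. When $\Gamma$ has an induced square, commensurability fails
even for groups acting on the standard complex itself (\cite[Thm 1.8]{Hu2}).

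Our second theorem says that the boundary determines the metric. The \textit{join factors} of
$\Gamma$ are the subgraphs spanned by the components of its complement graph. Two distinct
nonadjacent vertices are \textit{linked} if they have a common neighbor in their join factor. If
$\Gamma$ is not a join, this just means that they are at distance two. The classes of the
equivalence relation generated by linking are called \textit{linking classes}.

\begin{Thm2}
Let $\Gamma$ and $\Gamma'$ be tight. If $\partial X(\Gamma,\ell)$ is homeomorphic to
$\partial X(\Gamma',\ell')$, then there is an isomorphism $\sigma:\Gamma\to\Gamma'$ such that
$\ell'(\sigma v)/\ell(v)$ is constant on each linking class. In particular, if $\Gamma$ has just
one linking class, then the boundaries are homeomorphic iff the two Salvetti complexes are
isometric after rescaling.
\end{Thm2}

Odd cycles of length at least five have one linking class. So does almost every graph, because
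almost every graph has diameter two and connected complement. For these graphs Theorem 2 is a
rigidity statement of Mostow type, in which the topology of the boundary takes the place of the
fundamental group. It also shows that the Croke-Kleiner phenomenon is typical.

\begin{Cor3}
If $\Gamma$ is tight, then $A_\Gamma$ has continuum many pairwise nonhomeomorphic boundaries,
each of which determines $A_\Gamma$ up to quasi-isometry among all CAT(0) groups.
\end{Cor3}

Some hypothesis on $\Gamma$ is needed. The circle is a boundary of both $\Z^2$ and a hyperbolic
surface group, and Qing's result shows that Theorem 2 fails for the path on four vertices.
We do not know whether Theorem 1 holds for boundaries of $A_\Gamma$ other than the
$\partial X(\Gamma,\ell)$.

\section{The Croke-Kleiner Strategy}

The spaces of \cite{CK} and \cite{Mo} are covered by convex product regions called \textit{blocks}.
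The boundary of a block is a join, one factor of which is a sphere of \textit{poles}. Poles are
recognized by their local path components, and from this one deduces that a homeomorphism takes
block boundaries to block boundaries.

We follow this plan in Theorem A, but two of its ingredients are missing. The nerve of our blocks
is not a tree, and a general point of a block boundary need not have a local path component which
stays in that block boundary. We use instead the fact that a block boundary cuts $\partial X$ into
a bi-infinite sequence of connected pieces, which we call \textit{levels}. Shifting half of the
levels embeds $\partial X$ in itself, and invariance of domain then restricts where the boundary of
a flat can be sent.

Theorem B turns a homeomorphism of boundaries into a bijection of vertex sets. This step is a
version of the reconstruction in Huang's quasi-isometric classification (\cite{Hu1}). Hence the
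group $H$ of Theorem 1 acts on the vertices of $X$, although the bijections by which it acts need
not be quasi-isometries. Theorems C and D use the geometry of $Y$ to control this action. We then
straighten it one line at a time. That last step is the method of factor actions of \cite{HK},
which C. Horbez and Huang applied in a similar way to integrable measure equivalence (\cite{HH}).

Finally, lengths are visible because levels can be counted. This is the content of Theorem E,
from which Theorem 2 follows.

\section{Blocks and Levels}

From now on all defining graphs are tight, and $X=X(\Gamma,\ell)$. We write $\lk$ for links and
$\st$ for closed stars in a graph. By \cite{Se} and \cite{La}, finiteness of $\Out(A_\Gamma)$ amounts
to the following two conditions:
\begin{enumerate}
\item[(T1)] $\lk(v)\not\subset\st(a)$ for all distinct vertices $v$ and $a$.
\item[(T2)] $\Gamma-\st(v)$ is connected for every vertex $v$.
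\end{enumerate}
By (T1), no vertex is isolated and each $\Gamma-\st(v)$ has at least two vertices.

We identify the vertex set $V$ of $X$ with $A_\Gamma$. An induced subgraph $\Lambda$ gives a convex
subcomplex $X_\Lambda$ with vertex set $A_\Lambda$. Its translates are \textit{standard flats} when
$\Lambda$ is a clique, and \textit{standard lines} when $\Lambda$ is a vertex.

The \textit{extension graph} $\Gamma^e$ of S. Kim and T. Koberda (\cite{KiKo}) has the conjugates
of the generators as its vertices, two being adjacent if they commute. For $u=xvx^{-1}$ we call $v$
the \textit{label} of $u$, and we say that the edge from $x$ to $xv$ has \textit{class} $u$. The
classes of the edges at $x$ span a copy $\Gamma_x$ of $\Gamma$ in $\Gamma^e$. The \textit{block} of
$u$ is
\[
B_u=xX_{\st(v)}\cong\R\times X_{\lk(v)}.
\]
It is the union of the standard lines of class $u$, and $u$ translates its first factor. The first
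three statements below are standard (see \cite{KiKo} and \cite{Hu1}), and the fourth follows
from (T1).

\begin{fact}\label{fact:blocks}\hfill
\begin{enumerate}
\item A vertex $x$ lies in $B_u$ iff $u\in\Gamma_x$. So the family of blocks is locally finite.
\item $B_w$ contains an edge (equivalently, a line) of class $u$ iff $w\in\st(u)$. Adjacent
vertices of $\Gamma^e$ have adjacent labels.
\item Every clique of $\Gamma^e$ lies in some $\Gamma_x$. Maximal cliques $\{u_1,\dots,u_k\}$
correspond bijectively to maximal standard flats $B_{u_1}\cap\dots\cap B_{u_k}$.
\item For $u\in\Gamma_x$, the blocks $B_w$ with $w\in\Gamma_x\cap\st(u)$ intersect in the line of
class $u$ through $x$. The blocks $B_w$ with $w\in\Gamma_x$ intersect in $\{x\}$.
\end{enumerate}
\end{fact}

Recall that if closed convex sets have a common point, then the boundary of their intersection is
the intersection of their boundaries. We will extend geodesics in two ways.

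\begin{fact}\label{fact:extend}\hfill
\begin{enumerate}
\item Every geodesic segment in $X_\Lambda$ extends to a ray which eventually stays in a maximal
standard flat of $X_\Lambda$.
\item Suppose a geodesic arrives at a vertex $x$ through a box with edge classes $u_1,\dots,u_k$,
and $w\in\Gamma_x$ lies in no $\st(u_i)$. Then the geodesic can be continued along either half of
the line of class $w$ through $x$.
\end{enumerate}
\end{fact}

For (1), continue straight ahead in a flat containing the last box. For (2), note that in an
all-right spherical complex a vertex is at distance at least $\pi$ from any simplex missing its
closed star.

The boundary $\partial B_u$ is a suspension, and $u$ fixes it pointwise. We call its suspension points
$u^+$ and $u^-$ the \textit{poles} of $u$. We denote its equator by $E_u$ and its closed hemispheres
by $S_u^\pm$, and we put
\[
O_u^\pm=S_u^\pm-E_u,\qquad O_u=O_u^+\cup O_u^-.
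\]

Define the \textit{height} $h_u:X\to\R$ to be the function which vanishes at the vertex $1$, is affine
on boxes, increases by $1$ along each positively oriented edge of class $u$, and is constant along
all other edges. Its fibers are convex, and $h_u(ux)=h_u(x)+1$. Off $B_u$ it is locally constant
and integer valued. Every hyperplane of $X$ has the form $h_u^{-1}(j+\frac12)$.

\begin{lemma}\label{le:height}
Taking the limit of $h_u$ along geodesic rays defines a continuous map
\[
h_u:\partial X-E_u\to\Z\cup\{\pm\infty\},
\]
under which the preimage of $\pm\infty$ is $O_u^\pm$.
\end{lemma}

\begin{proof}
Along any ray going out to $O_u^\pm$ the limit is $\pm\infty$, since $h_u$ is Lipschitz. Along a ray
going out to $\zeta\notin\partial B_u$, the distance to $B_u$ tends to infinity. So $h_u$ is
eventually constant, and any two such rays are eventually joined by segments missing $B_u$.
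Thus the map is well-defined.

For continuity, base all rays at a point of $B_u$. Along such a ray $h_u$ is affine until the ray
leaves $B_u$, and constant afterwards. If $r(T)\notin B_u$, then all nearby rays lie in the same
component of $X-B_u$ at time $T$, and so have the same limit. If $r$ goes out to $O_u^+$ and
$h_u(r(T))>j>h_u(r(0))$, then all nearby rays have limit greater than $j$. The case of $O_u^-$ is
symmetric.
\end{proof}

The open sets $U_u(j)=\{\zeta\in\partial X\mid h_u(\zeta)=j\}$, for $j\in\Z$, are the \textit{levels}
of $u$. They partition $\partial X-\partial B_u$, and $uU_u(j)=U_u(j+1)$.

\begin{corollary}\label{co:levels}\hfill
\begin{enumerate}
\item The levels of $u$ all have the same frontier, and it lies in $E_u$.
\item A connected subset of $\partial X-E_u$ which meets $O_u^\pm$ is contained in $O_u^\pm$.
\item If $w\in\st(u)$, then $w^\pm\in\partial B_u$. Otherwise $h_u$ has a constant value $j$ on
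$B_w$, and $O_w\subset U_u(j)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Continuity gives (1) and (2), since $u$ fixes $E_u$ and permutes the levels transitively. For (3)
use Fact \ref{fact:blocks}(2), noting that if $w\notin\st(u)$, then $h_w$ is constant on $B_u$, so that
$O_w$ misses $\partial B_u$.
\end{proof}

\begin{lemma}\label{le:limit}
Every point of $S_u^\pm$ is the limit, as $j\to\pm\infty$, of a sequence $\zeta_j\in U_u(j)$.
In particular $\partial B_u$ is nowhere dense.
\end{lemma}

\begin{proof}
The set of such limits is closed, so it suffices to treat the endpoint of a ray $r\subset B_u$ going
out to $O_u^\pm$. Let $v$ be the label of $u$ and choose $a\notin\st(v)$. For each height $j$ attained
by $r$, there is a vertex $x_j\in B_u$ of height $j$ uniformly close to $r$. Then $x_ja$ has height
$j$ and lies outside $B_u$. Extend $[r(0),x_ja]$ to a ray and let $\zeta_j$ be its endpoint.
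\end{proof}

Fix a metric $\dist$ inducing the cone topology on $\partial X$.

\begin{lemma}\label{le:null}
For each $\delta>0$, all but finitely many $u\in\Gamma^e$ have the property that
$\dist(u^+,u^-)<\delta$ and the Hausdorff distance between $S_u^+$ and $S_u^-$ is less than $\delta$.
\end{lemma}

\begin{proof}
Reflect $B_u$ in its slice of height $0$, and apply $u^{-2j}$ to $h_u^{-1}(j)$ for each $j\in\Z$.
These maps fit together to give an isometric involution of $X$ which exchanges the two poles and
the two hemispheres. It fixes $h_u^{-1}(0)$ pointwise, and hence fixes the ball of radius
$d(1,B_u)$ about $1$. So it moves points of $\partial X$ uniformly little when $d(1,B_u)$ is large.
Now use local finiteness.
\end{proof}

Let $F$ be a maximal standard flat with clique $\{u_1,\dots,u_k\}$; note that $k\ge2$. The sphere
$\partial F$ is a union of closed simplices with vertices $u_1^{\epsilon_1},\dots,u_k^{\epsilon_k}$,
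where the $\epsilon_i$ are signs. We call the \textit{interiors} of these simplices \textit{chambers}.

\begin{lemma}\label{le:chambers}\hfill
\begin{enumerate}
\item Every chamber $s$ has an open neighborhood $N_s$ in $\partial X$ such that any connected subset
of $N_s$ meeting $s$ is contained in $s$.
\item The union of the chambers is dense in $\partial X$. The union of those with vertex $u^\pm$ is
dense in $S_u^\pm$. The union of the spheres $E_u\cap\partial F$, over maximal standard flats
$F\subset B_u$, is dense in $E_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $s=\bigcap O_{u_i}^{\epsilon_i}$, so by Corollary \ref{co:levels}(2) we may take
$N_s=\partial X-\bigcup E_{u_i}$. For (2), apply Fact \ref{fact:extend}(1) to long initial segments
of rays in $X$ and in $X_{\lk(v)}$, where $v$ is the label of $u$.
\end{proof}

\section{Some Connectivity Calculations}

Let $W_u(j)$ be the subgraph of $\Gamma^e$ spanned by those $w\notin\st(u)$ for which $h_u=j$
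on $B_w$.

\begin{lemma}\label{le:graphs}\hfill
\begin{enumerate}
\item If $v\in\Gamma$ and $\Delta\subsetneq\lk(v)$ is a set of vertices, then $\Gamma-\Delta$ is connected.
\item Each $W_u(j)$ is connected and contains an edge.
\item If $u\in\Gamma^e$ and $\Pi\subsetneq\lk(u)$ is a set of vertices, then $\Gamma^e-\Pi$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (T1), each vertex of the nonempty set $\lk(v)-\Delta$ is adjacent both to $v$ and to a vertex
of the connected graph $\Gamma-\st(v)$.

(2) Let $v$ be the label of $u$. The graph $W_u(j)$ is the union of the graphs $\Gamma_y-\st(u)$,
where $y$ runs over the vertices of the connected subcomplex $h_u^{-1}(j)$. Each of these contains
a copy of $\Gamma-\st(v)$, and hence an edge. It suffices to show that each is connected and that
they intersect for neighboring $y$.

If $y\in B_u$, then $\Gamma_y-\st(u)$ is connected by (T2). Otherwise take a shortest edge path
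from $y$ to $B_u$. Its last edge has a label $a\notin\st(v)$. If $w\in\Gamma_y\cap\st(u)$, then the
convex subcomplex $B_w$ contains $y$ and meets $B_u$, so it contains this path. Therefore the label
of $w$ lies in $\lk(v)\cap\lk(a)$. By (T1) this is a proper subset of $\lk(v)$, so (1) applies.

Now let $y$ and $y'$ span an edge of $h_u^{-1}(j)$, with class $w\ne u$ and label $b$. If $b=v$, then
$w\in\Gamma_y\cap\Gamma_{y'}-\st(u)$. If $b\ne v$, choose $a\in\lk(b)-\st(v)$. Then
$yay^{-1}\in\Gamma_y\cap\Gamma_{y'}-\st(u)$.

(3) By (T1), each $w\in\lk(u)$ has a neighbor in some $W_u(j)$. Conjugating by powers of $u$, we
see that it has a neighbor in every $W_u(j)$. Now argue as in (1).
\end{proof}

\begin{corollary}\label{co:connected}\hfill
\begin{enumerate}
\item Every level is connected.
\item Let $\Pi\subsetneq\lk(u)$. If $T\subset\partial X$ misses $O_w$ for every $w\notin\Pi$, then
$\partial X-T$ is connected.
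\end{enumerate}
\end{corollary}

\begin{proof}
Open hemispheres are connected, and if $w_1$ and $w_2$ are adjacent, then each of $O_{w_1}^\pm$
meets each of $O_{w_2}^\pm$. So the union of the $O_w$ over a connected subgraph with an edge is
connected.

For the subgraph $W_u(j)$ this union lies in $U_u(j)$. A chamber meeting $U_u(j)$ comes from a
maximal clique not containing $u$. So it lies in $O_w$ for some $w\notin\st(u)$, and necessarily
$w\in W_u(j)$. Hence the union is dense in $U_u(j)$, proving (1). For the subgraph $\Gamma^e-\Pi$
the union misses $T$. It contains every chamber, since no maximal clique lies in $\lk(u)$. So it is
dense in $\partial X$, proving (2).
\end{proof}

For $\zeta\in\partial X$, write $\Pi(\zeta)=\{w\in\Gamma^e\mid\zeta\in\partial B_w\}$.

\begin{lemma}\label{le:irrational}
If $\zeta$ lies in no $O_w$, then $\Pi(\zeta)\subsetneq\lk(u)$ for some $u\in\Gamma^e$.
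\end{lemma}

\begin{proof}
Choose a combinatorial geodesic ray $x_0,x_1,\dots$ at finite Hausdorff distance from a ray going out
to $\zeta$. After discarding an initial segment and translating, we may assume that $x_0=1$ and that
every label which occurs on the ray occurs infinitely often. Let $\Lambda$ be the subgraph spanned by
these labels, so that $\zeta\in\partial X_\Lambda$. If $\Lambda$ were a clique, $\zeta$ would lie in
$O_a$ for some $a\in\Lambda$. So $\Lambda$ contains distinct nonadjacent vertices $a$ and $c$. Let
$\Lambda^\perp$ be the subgraph spanned by the vertices adjacent to all of $\Lambda$.

Let $w\in\Pi(\zeta)$ have label $v$, and put $Q=B_w\cap h_w^{-1}(0)$. Since $\zeta\in E_w=\partial Q$,
the $x_n$ stay a bounded distance from $Q$. A hyperplane which crosses our ray and misses $Q$
separates $Q$ either from $x_0$ or from all but finitely many $x_n$. So there are only finitely many
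such hyperplanes. Thus every vertex of $\Lambda$ is the label of a hyperplane meeting both
$X_\Lambda$ and $Q$, and in particular $v\in\Lambda^\perp$.

A shortest edge path from $X_\Lambda$ to $Q$ crosses only hyperplanes separating these two
subcomplexes. These cross all the hyperplanes just found, so their labels lie in $\Lambda^\perp$.
Therefore $Q$ contains a vertex $gk$ with $g\in A_\Lambda$ and $k\in A_{\Lambda^\perp}$, and
\[
w=gkvk^{-1}g^{-1}\in A_{\Lambda^\perp}.
\]
This shows that $\Pi(\zeta)\subset\lk(a)\cap\lk(c)$ in $\Gamma^e$, which is a proper subset of
$\lk(a)$ by (T1).
\end{proof}

\section{Homeomorphisms of Boundaries}

In this section $X'=X(\Gamma',\ell')$, and $\phi:\partial X\to\partial X'$ is a homeomorphism. We use
the same notation for blocks, levels and heights in both spaces.

\subsection{Recognizing Poles}

\begin{lemma}\label{le:unbranched}
Let $s$ be a chamber of $\partial X$ and $U$ a level in $\partial X'$. If $\phi(s)$ meets $U$, then
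$\phi(s)\subset U$.
\end{lemma}

\begin{proof}
Write $U=U_w(j)$ and suppose the lemma fails. As $\phi(s)$ is connected, some point
$q\in\phi(s)-U$ is a limit of points of $\phi(s)\cap U$. By Corollary \ref{co:levels}(1), $q\in E_w$.

Define $\iota:\partial X'\to\partial X'$ to be $w$ on the closed set
$\partial B_w\cup\bigcup_{i\ge j}U_w(i)$ and the identity on the closed set
$\partial B_w\cup\bigcup_{i<j}U_w(i)$. These rules agree on $\partial B_w$. So $\iota$ is a continuous
injection which fixes $q$ and whose image misses $U$.

Choose an open ball $D$ about $q$ in the manifold $\phi(s)$, so small that
$\iota(D)\subset\phi(N_s)$. Since $\iota(D)$ is connected and contains $q$, Lemma
\ref{le:chambers}(1) gives $\iota(D)\subset\phi(s)$. By invariance of domain, $\iota(D)$ is a
neighborhood of $q$ in $\phi(s)$. Hence it meets $U$, a contradiction.
\end{proof}

\begin{ThmA}
There is a unique isomorphism $u\mapsto u'$ from $\Gamma^e$ to $(\Gamma')^e$ such that
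$\phi(\partial B_u)=\partial B_{u'}$. Moreover, $\phi$ takes the poles and hemispheres of $u$ to
those of $u'$, and there are bijections $f_u:\Z\to\Z$ with
\[
\phi\bigl(U_u(j)\bigr)=U_{u'}\bigl(f_u(j)\bigr).
\]
If $\phi(u^+)=(u')^\epsilon$, then $\epsilon f_u(j)\to\pm\infty$ as $j\to\pm\infty$.
\end{ThmA}

\begin{proof}
Put $\zeta=\phi(u^+)$ and $T=\phi(S_u^+)$. By Lemma \ref{le:height} and Corollary
\ref{co:connected}(1), the components of $\partial X'-T$ are the open sets $\phi(U_u(j))$ and the
nowhere dense set $\phi(O_u^-)$. In particular $T$ separates $\partial X'$.

We first show that $\zeta\in O_w$ for some $w$. If $w\notin\Pi(\zeta)$, then $\zeta$ lies in a level
$U$ of $w$. The image of every chamber with vertex $u^+$ meets the open set $U$, and so lies in $U$.
These images are dense in $T$. Hence $T\subset\overline U$, and $T$ misses $O_w$. If $\zeta$ lay in no
$O_w$, then Lemma \ref{le:irrational} and Corollary \ref{co:connected}(2) would show that $T$ does
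not separate.

So fix $w$ with $\zeta\in O_w$. Let $s$ be a chamber with vertex $u^+$. A short arc from $u^+$ into $s$
has image missing $E_w$, and this image therefore lies in $O_w$. Thus $\phi(s)$ is contained in no
level of $w$, and by Lemma \ref{le:unbranched} it meets none. It follows that $T\subset\partial B_w$.

The common frontier of the levels of $w$ must lie in $T$. Otherwise, a point of this frontier together
with all the levels of $w$ would be a dense connected subset of $\partial X'-T$. So each level of $w$
is open, closed and connected in $\partial X'-T$, and hence equals some $\phi(U_u(j))$. Every $j$
occurs, since the levels of $w$ have dense union. This gives the bijection $f_u$, and shows that
$\phi(\partial B_u)=\partial B_w$.

By Corollary \ref{co:levels}(3) the set $\partial B_w$ determines $\st(w)$, which by (T1)
determines $w$. So $u'=w$ is well-defined, and $\phi^{-1}$ provides an inverse to $u\mapsto u'$.
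If $u_1\in\st(u)$, then $\zeta\in O_{u'}\cap\partial B_{u_1'}$, so $u_1'\in\st(u')$. The same holds
for $\phi^{-1}$, and we have an isomorphism of graphs. Poles go to poles because
\[
\{u^+,u^-\}=\bigcap_{u_1\in\st(u)}\partial B_{u_1}.
\]
Finally, choose $\zeta_j\in U_u(j)$ converging to $u^\pm$ as $j\to\pm\infty$. Continuity of $h_{u'}$
at its poles gives the limits of $f_u$. These limits, with Lemmas \ref{le:limit} and
\ref{le:height}, show that $\phi$ maps each hemisphere into a hemisphere. So does $\phi^{-1}$, which
completes the proof.
\end{proof}

\subsection{Recognizing Vertices}

\begin{ThmB}
There is a unique bijection $\Phi$ from the vertices of $X$ to those of $X'$ with
$h_{u'}(\Phi x)=f_u(h_u(x))$ for all $u$ and $x$. It takes the vertices of each standard line of class
$u$ onto those of a standard line of class $u'$. In particular, $u\mapsto u'$ restricts to an
isomorphism $\Gamma_x\to\Gamma'_{\Phi x}$.
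\end{ThmB}

\begin{proof}
The isomorphism of Theorem A matches each maximal standard flat $F$ with a maximal standard flat $F'$.
Suppose $u$ is not in the clique of $F$. Then this clique contains some $w\notin\st(u)$, and $h_u$ is
constant on $F$ with value $h_u(w^+)$. Hence $h_{u'}$ is constant on $F'$ with value $f_u(h_u(F))$.
If instead $u$ is in the clique, then $F'$ crosses every hyperplane of class $u'$.

Let $F_1,\dots,F_m$ be the maximal standard flats through $x$. By the previous paragraph, no hyperplane
separates two of the $F_i'$. So these convex subcomplexes intersect pairwise, and by the Helly property
they share a vertex $\Phi x$. Each $u$ is missing from the clique of some $F_i$, so
$h_{u'}(\Phi x)=f_u(h_u(x))$ for all $u$. A vertex is determined by its heights. Thus $\Phi$ is unique,
and $\phi^{-1}$ provides its inverse. Two distinct vertices lie on a line of class $u$ exactly when
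$h_u$ is the only height on which they differ, and the remaining statements follow.
\end{proof}

\section{Stabilizers of Blocks}

Let $H$ and $Y$ be as in Theorem 1, and identify $\partial Y$ with $\partial X$. The constructions of
the last section respect composition. So $H$ acts compatibly on $\Gamma^e$, on the set of levels, and on
$V$. Let $H_u$ be the stabilizer of $u$, and let $K_u$ be the subgroup, of index at most two, which
fixes both poles. Fix a compact set $D\subset Y$ with $HD=Y$.

In this section and the next, all angles are measured in $Y$. An element $g\in H$ of infinite order is
hyperbolic, and we write $g^{\pm\infty}$ for the ends of its axes. We need the following known results.

\begin{fact}\label{fact:cat0}\hfill
\begin{enumerate}
\item \cite[Ch II.9]{BH} The angle $\angle_y(\zeta,\eta)$ is upper semicontinuous in
$(y,\zeta,\eta)$. The Tits angle $\Tits$ is lower semicontinuous in the cone topology. It defines a
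finer topology, in which balls of radius less than $\pi$ are connected.
\item \cite{Sw} Every infinite CAT(0) group has an element of infinite order. If subgroups
$K_1,\dots,K_m$ of $H$ act cocompactly on closed convex sets $C_1,\dots,C_m$, then $\bigcap K_i$ acts
cocompactly on a nonempty closed convex set with boundary $\bigcap\partial C_i$, namely an
intersection of large neighborhoods of the $C_i$.
\item \cite{PS} ($\pi$-convergence) Let $g\in H$ be hyperbolic and $0<\delta<\pi$. If
$\Tits(\zeta,g^{-\infty})>\pi-\delta$, then every accumulation point of $(g^n\zeta)_{n\ge0}$ is within
Tits angle $\delta$ of $g^{+\infty}$.
\end{enumerate}
\end{fact}

Upper semicontinuity and Lemma \ref{le:null} give the following.

\begin{fact}\label{fact:finite}
For each $\alpha>0$, only finitely many $u$ satisfy $\angle_y(u^+,u^-)\ge\alpha$ for some $y\in D$.
\end{fact}

\begin{lemma}\label{le:zoom}
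Let $r$ be a ray in $Y$ going out to $\zeta$. Suppose that $t_i\to\infty$, that $g_i\in H$, and that
the points $g_ir(t_i)$ are bounded. If $\dist(g_i\zeta_i,g_i\zeta)\to0$, then $\zeta_i\to\zeta$.
\end{lemma}

\begin{proof}
Let $b_\eta(y,z)$ denote the change in a Busemann function of $\eta$ from $y$ to $z$. This is
$H$-invariant and continuous in all three variables. Translating by $g_i$ and using compactness, we get
\[
\lim_{i\to\infty}b_{\zeta_i}\bigl(r(t_i),r(t_i+1)\bigr)
=\lim_{i\to\infty}b_{\zeta}\bigl(r(t_i),r(t_i+1)\bigr)=-1.
\]
Busemann functions are convex, so their slopes along $r$ are no larger at earlier times. Hence any
accumulation point $\eta$ of $(\zeta_i)$ satisfies $b_\eta(r(0),r(t))=-t$ for all $t$. This means that
$r$ goes out to $\eta$.
\end{proof}

\subsection{Convexity}

\begin{ThmC}
The group $K_u$ acts cocompactly on a closed convex set $C_u=\R\times Q_u\subset Y$, where $u^+$ is an end
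of the factor $\R$ and $\partial C_u=\partial B_u$.
\end{ThmC}

\begin{proof}
We begin with the following claim.

\begin{claim}
Every ray $r$ in $Y$ going out to a point $\zeta\in O_u$ stays a bounded distance from a $K_u$-orbit.
\end{claim}

Say $\zeta\in O_u^+$, and suppose the distance from $r(t_i)$ to an orbit tends to infinity. Choose
$g_i\in H$ with $g_ir(t_i)\in D$. The vertices $g_iu$ take no value infinitely often, since otherwise
infinitely many $g_i^{-1}$ would lie in a single coset $K_ug$. The sets $g_iS_u^\pm$ are the
hemispheres of $g_iu$. So Lemma \ref{le:null} provides $\zeta_i\in S_u^-$ with
$\dist(g_i\zeta_i,g_i\zeta)\to0$. By Lemma \ref{le:zoom}, $\zeta$ lies in the closed set $S_u^-$. This
contradiction proves the claim.

Now let $r$ go out to $u^+$. By the claim there are $t_i\to\infty$ and $k_i\in K_u$ such that the paths
$t\mapsto k_ir(t_i+t)$ converge to a geodesic line $c$ with $c(+\infty)=u^+$. We show that $kc$ is
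parallel to $c$ for every $k\in K_u$. Since $K_u$ fixes $u^+$, the displacement of each of its elements
is nonincreasing along both $r$ and $c$. Suppose that some $k$ moves $c(\tau_1)$ further than
$c(\tau_2)$, where $\tau_1<\tau_2$. Choose $R$ between these two displacements and different from the
displacement of every element of $K_u$ at either point. Set
\[
N(y)=\#\{g\in K_u\mid d(y,gy)<R\}.
\]
Then $N(c(\tau_1))<N(c(\tau_2))$, and $N$ is constant near each of these points. On the other hand,
$N$ is $K_u$-invariant, bounded on $Y$, and nondecreasing along $r$. So it is eventually constant along
$r$, and passing to the limit gives $N(c(\tau_1))=N(c(\tau_2))$, a contradiction.

Thus $K_u$ preserves the union $C_u=\R\times Q_u$ of the lines parallel to $c$. By the claim,
$\partial C_u$ contains $O_u$ and hence its closure $\partial B_u$. In particular
$u^-\in\partial C_u$, so $\angle_y(u^+,u^-)$ has a constant positive value on $C_u$. By Fact
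\ref{fact:finite}, the elements $g$ for which $gC_u$ meets $D$ lie in finitely many cosets $gK_u$.
Therefore $K_u$ acts cocompactly on $C_u$.

It remains to prove that $\partial C_u\subset\partial B_u$. The space $\partial C_u$ is the suspension
of $\partial Q_u\neq\emptyset$. Let $\psi_t$ be a flow on it which fixes the suspension points and whose
other orbits are the open suspension arcs, or \textit{longitudes}. Let $s\subset\partial F$ be a chamber
with vertex $u^+$, and let $p\in s$. The set
\[
I=\{t\in\R\mid\psi_t(p)\in\partial F\}
\]
is closed and contains $0$. Given $t\in I$, choose an open ball $B$ about $\psi_t(p)$ in the sphere
$\partial F$ such that $\psi_{-t}(B)\subset N_s$. By Lemma \ref{le:chambers}(1) and invariance of
domain, $\psi_{-t}(B)$ is a neighborhood of $p$ in $s$. The same lemma shows that $\psi_\tau(p)\in s$
for small $\tau$. So $\psi_{t+\tau}(p)\in B$ for small $\tau$. Thus $I$ is open, and $I=\R$.

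Such points $p$ are dense in $S_u^+$, so $\psi_t(S_u^+)\subset\partial B_u$ for all $t$. Near $u^+$ every
longitude misses $E_u$, and so lies in $S_u^+$ by Corollary \ref{co:levels}(2). Hence every longitude
lies in the closed set $\partial B_u$.
\end{proof}

\subsection{Translations}

\begin{lemma}\label{le:translations}\hfill
\begin{enumerate}
\item The stabilizer in $H$ of a vertex of $X$ is finite.
\item For each standard line $L$, of class $u$, there is a hyperbolic element $t_L$ in the center of
$K_u$ with $t_L^{\pm\infty}=u^\pm$. It preserves the vertex set of $L$ and lies in $K_w$ whenever
$L\subset B_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We combine Theorem C with Facts \ref{fact:cat0}(2) and \ref{fact:blocks}(4). The group
$\bigcap_{w\in\Gamma_x}K_w$ acts geometrically on a convex set with empty boundary, so it is finite.
The stabilizer of $x$ permutes the finitely many poles of the $w\in\Gamma_x$, and (1) follows.

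For $x\in L$, the blocks containing $L$ are the $B_w$ with $w\in\Gamma_x\cap\st(u)$. The intersection of
the corresponding $K_w$ preserves the vertex set of $L$ and acts geometrically on a convex set with
boundary $\{u^+,u^-\}$. So it contains a hyperbolic element $t$ with $t^{\pm\infty}=u^\pm$. Any
$k\in K_u$ fixes $t^{+\infty}$, so the elements $t^{-n}kt^n$, $n\ge0$, move a given point a bounded
distance. Two of them coincide, and $k$ commutes with a power of $t$. By Theorem C, $K_u$ is finitely
generated. Hence some positive power of $t$ is central in $K_u$.
\end{proof}

\begin{lemma}\label{le:dynamics}
Let $L$ have class $u$, and let $t=t_L$.
\begin{enumerate}
\item Let $x$ be a vertex of $L$ and $\eta$ a pole of some $a\in\Gamma_x-\st(u)$. As $n\to\pm\infty$, we
have $h_u(t^nx)\to\pm\infty$ and $t^n\eta\to u^\pm$.
\item The group $\langle t\rangle$ acts freely on the levels of $u$, with finitely many orbits.
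\item If $w$ is adjacent to $u$, then $\Tits(u^+,w^+)=\pi/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vertices $t^nx$ of $L$ are distinct, and $t^n\eta$ is an end of a line through $t^nx$ whose class
is not in $\st(u)$. By Fact \ref{fact:extend}(2), the ray in $X$ from $x$ to $t^n\eta$ follows $L$ as far
as $t^nx$. So it suffices to prove the statement about heights. Suppose $h_u(t^{n_i}x)\to-\infty$ for
some $n_i\to+\infty$. Then $t^{n_i}\eta\to u^-=t^{n_i}u^-$. Apply Lemma \ref{le:zoom} to the negative
half of an axis of $t$, with $g_i=t^{n_i}$ and $\zeta_i=\eta$. We get $\eta=u^-$, which is absurd. The
case $n\to-\infty$ is symmetric.

(2) By (1), each orbit is infinite and contains a level of negative height which $t$ sends to a level
of nonnegative height. By the last statement of Theorem A, there are only finitely many such levels.

(3) Choose $x$ with $u,w\in\Gamma_x$, and take $L$ through $x$. By (T1), $w$ has a neighbor
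$a\in\Gamma_x-\st(u)$. For either pole $\eta$ of $a$, part (1) and lower semicontinuity give
\[
\Tits(u^\pm,\eta)=\lim_{n\to\infty}\Tits(u^\pm,t^{\mp n}\eta)\ge\Tits(u^+,u^-)=\pi.
\]
Since $\Tits(u^+,u^-)=\pi$, the poles of $u$ are the suspension points of $\partial C_u$, and likewise
for $a$. As $w^+\in\partial C_u\cap\partial C_a$, it is within $\pi/2$ of a pole of $u$ and within
$\pi/2$ of a pole of $a$. By the triangle inequality both of these angles equal $\pi/2$.
\end{proof}

Let $F$ be a maximal standard flat with clique $\{u_1,\dots,u_k\}$, and choose a vertex $x\in F$. Let
$t_1,\dots,t_k$ be the translations of the coordinate lines of $F$ through $x$. Each $t_i$ lies in every
$K_{u_j}$, so they commute. For $j\ne i$, the element $t_i$ fixes the level of $u_j$ of height
$h_{u_j}(x)$. By the Flat Torus Theorem (\cite[Ch II.7]{BH}) and Lemma \ref{le:dynamics}(3), the $t_i$ act
on a $k$-flat $F_Y\subset Y$ as translations in the mutually orthogonal directions $u_i^+$.

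\subsection{The Action on Levels}

So far, an element of $K_u$ might shift different $\langle t_L\rangle$-orbits of levels by different
amounts. To exclude this, let $\beta:K_u\to\R$ be the homomorphism recording translation along the
first factor of $C_u$. Note that $\beta(t_L)\neq0$.

\begin{lemma}\label{le:nodrift}
If $g\in K_u$ fixes a level of $u$, then $\beta(g)=0$.
\end{lemma}

\begin{proof}
We may assume that $g$ has infinite order, so that it has an axis in $C_u$.

\begin{claim}
For every such $g$, we have $g^{+\infty}\in E_u$.
\end{claim}

Suppose instead that $g^{+\infty}\in O_u^+$, the other hemisphere being similar. For small $\delta$, the
closed Tits $\delta$-ball about $g^{+\infty}$ misses $E_u$. Being connected, it lies in $O_u^+$. Since $g$
commutes with $t_L$, it fixes levels of arbitrarily large height. By Lemma \ref{le:limit} and lower
semicontinuity, one of these levels $U$ contains a point $\zeta$ with
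$\Tits(\zeta,g^{-\infty})>\pi-\delta$. By $\pi$-convergence, the points $g^n\zeta\in U$ accumulate in
$O_u^+$. This contradicts Corollary \ref{co:levels}(1) and proves the claim.

Now take a maximal standard flat $F$ as above, with $u_1=u$. Let $\Sigma\subset\partial F_Y$ be the
$(k-2)$-sphere of directions orthogonal to $u^+$. The ends of the nontrivial elements of
$\langle t_2,\dots,t_k\rangle$ are dense in $\Sigma$. They lie in $\bigcap\partial C_{u_i}=\partial F$,
and by the claim they lie in $E_u$. So $\Sigma\subset E_u\cap\partial F$. The latter set is also a
$(k-2)$-sphere, and a sphere cannot be embedded in a proper subset of itself. Thus
$\Sigma=E_u\cap\partial F$.

The Tits angle to $u^+$ is continuous on the suspension $\partial C_u$. By Lemma \ref{le:chambers}(2), it
is therefore equal to $\pi/2$ on all of $E_u$. The claim now shows that the axis of $g$ is orthogonal to
the factor $\R$, so $\beta(g)=0$.
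\end{proof}

\begin{corollary}\label{co:factor}
The image of $H_u$ in the permutation group of the levels of $u$ contains $\langle t_L\rangle$ with
finite index.
\end{corollary}

\begin{proof}
The group $K_u$ commutes with $t_L$, so a finite index subgroup preserves each of the finitely many
$\langle t_L\rangle$-orbits of levels. Let $g$ be in this subgroup and let $U$ be a level. Then
$gU=t_L^nU$ for some $n$. By Lemma \ref{le:nodrift}, $n=\beta(g)/\beta(t_L)$, which does not depend on $U$.
\end{proof}

\section{The Proof of Theorem 1}

\begin{ThmD}
The group $H$ has finitely many orbits on $\Gamma^e$, and it acts on $V$ with finite stabilizers and
finitely many orbits.
\end{ThmD}

\begin{proof}
Let $F$, $u_i$, $t_i$ and $F_Y$ be as above. Every $y\in F_Y$ satisfies $\angle_y(u_i^+,u_i^-)=\pi$ for
all $i$. If $gy\in D$, then all the $gu_i$ lie in the finite set given by Fact \ref{fact:finite}. So
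there are finitely many orbits of maximal cliques, and hence of vertices of $\Gamma^e$.

For $i\ne j$, Corollary \ref{co:factor} shows that a positive power of $t_i$ acts on the levels of $u_j$ as
a power of $t_j$. Since it fixes one level, it fixes them all. The heights $h_{u_1},\dots,h_{u_k}$ are
coordinates on the vertices of $F$. Thus suitable powers of the $t_i$ act on separate coordinates, each with
finitely many orbits. So the vertices of $F$ lie in finitely many $H$-orbits, and every vertex lies in some
$F$. Stabilizers are finite by Lemma \ref{le:translations}(1).
\end{proof}

We now build an $H$-invariant graph on $V$. Let $u$ run over representatives of the $H$-orbits in
$\Gamma^e$, identify the set of levels of $u$ with $\Z$, and choose a line $L$ of class $u$. If $t_L$ has
$m$ orbits of levels, choose a bijection $p_u:\Z\to\Z$ with $p_u(t_Lj)=p_u(j)+m$. Let $G_u$ be the graph
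on the levels of $u$ whose edges are the $H_u$-translates of the pairs $\{i,j\}$ with
$|p_u(i)-p_u(j)|=1$. By Corollary \ref{co:factor} it has finitely many $\langle t_L\rangle$-orbits of
edges. So there is an $M$ such that every edge $\{i,j\}$ satisfies
\[
|p_u(i)-p_u(j)|\le M.
\]
By Theorem D, one $M$ works for all the representatives. For each remaining vertex $w$ of $\Gamma^e$,
choose an element of $H$ carrying a representative to $w$, and use it to define $G_w$ and $p_w$. The graph
$G_w$ does not depend on this choice.

Let $\mathcal G$ be the graph on $V$ in which two vertices of a standard line of class $u$ are joined
whenever their heights are adjacent in $G_u$. It is connected, locally finite and $H$-invariant. By
Theorem D the action of $H$ on $\mathcal G$ is geometric, so $H$ is quasi-isometric to $\mathcal G$.

To each oriented edge of $X$ with class $u$ and label $v$, running from height $j$ to height $j+1$, assign
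the element
\[
v^{\,p_u(j+1)-p_u(j)}\in A_\Gamma.
\]
Opposite edges of a square receive the same element, and adjacent edges receive commuting elements. Since
$X$ is simply connected, multiplying along edge paths from $1$ defines a map $\Psi:V\to A_\Gamma$. It takes
the vertices of each standard line bijectively to those of a standard line with the same label, so it is
onto.

If $x\ne y$, write $x^{-1}y=v_1^{n_1}\cdots v_k^{n_k}$ with $k$ minimal. Then
$\Psi(x)^{-1}\Psi(y)=v_1^{m_1}\cdots v_k^{m_k}$ with every $m_i\ne0$. Whether two syllables can be combined
by commuting past others depends only on the sequence of labels. So this word is also reduced, and
$\Psi(x)\ne\Psi(y)$ by the normal form theorem.

Thus $\Psi$ identifies $\mathcal G$ with a graph on $A_\Gamma$ which contains the standard Cayley graph and
whose edges have word length at most $M$. Hence $\mathcal G$ is quasi-isometric to $A_\Gamma$, and Theorem 1
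is proved. \qed

\section{The Proof of Theorem 2}

We return to a homeomorphism $\phi:\partial X\to\partial X'$. Let $b$ and $c$ be adjacent vertices of
$\Gamma^e$. The poles $b^+$ and $c^+$ are joined by a quarter circle, which bounds a quadrant in a standard
flat. For $\rho\in[0,\infty]$, let $z(\rho)$ be the direction in this quadrant which advances $\rho$ edges
of class $b$ for each edge of class $c$. Parametrize the quarter circle between $\phi(b^+)$ and
$\phi(c^+)$ by $z'(\rho)$ in the same way. These parameters count edges and take no account of their lengths.

\begin{ThmE}
If the labels of $b$ and $c$ lie in the same join factor, then $\phi(z(\rho))=z'(\rho)$ for all $\rho$.
\end{ThmE}

\begin{proof}
After translating, we may assume that $b$ and $c$ are generators and that $\Phi(1)=1$. Put $f=\pm f_b$
and $g=\pm f_c$, with the signs chosen so that both tend to $+\infty$ at $+\infty$.

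\begin{claim}
There is an increasing homeomorphism $\psi$ of $[0,\infty]$ with $\phi(z(\rho))=z'(\psi(\rho))$. If
$n,m\to\infty$ and $n/m\to\rho$, then $f(n)/g(m)\to\psi(\rho)$.
\end{claim}

Let $b=v_0,v_1,\dots,v_k=c$ be a shortest path in the complement graph of $\Gamma$. Then $k\ge2$, and
$v_0,\dots,v_{k-2}$ commute with $c$. Let $\gamma_n$ be the edge path from $1$ spelled by
$b^nv_1\cdots v_{k-2}$. By Fact \ref{fact:extend}(2) it is a geodesic. Together with the segment $[1,c^m]$ it
spans a flat rectangle in $B_c$, whose far corner we call $y$. Since $v_{k-1}$ commutes with neither
$v_{k-2}$ nor $c$, the diagonal $[1,y]$ continues as a geodesic along the line labeled $v_{k-1}$ through $y$.
Let $\zeta_{n,m}$ be an end of this line. If $n,m\to\infty$ and $n/m\to\rho$, then $\zeta_{n,m}\to z(\rho)$.

Now apply $\Phi$ to the endpoints and turning points of $\gamma_n$. By Theorems A and B, the images are joined
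by nondegenerate segments of standard lines, whose classes are adjacent to $c'$. Consecutive classes are
distinct and nonadjacent. So these segments form a geodesic $\gamma_n'$, which with the segment
$[1,\Phi(c^m)]$ spans a flat rectangle with far corner $\Phi y$. For large $n$ and $m$, the first segment of
$\gamma_n'$ runs $f(n)$ edges toward $\phi(b^+)$, and the other side of the rectangle runs $g(m)$ edges toward
$\phi(c^+)$.

Fact \ref{fact:extend}(2) applies at $\Phi y$ just as it did at $y$. So the ray from $1$ to
$\phi(\zeta_{n,m})$ begins with the diagonal of the new rectangle. For a distance tending to infinity, this
diagonal runs in the quadrant of $\phi(b^+)$ and $\phi(c^+)$, in a direction $z'(\rho_{n,m})$. The later
segments of $\gamma_n'$ may be very long, but they can only increase $\rho_{n,m}$. That is,
$\rho_{n,m}\ge f(n)/g(m)$. By continuity of $\phi$, the point $\phi(z(\rho))$ has the form
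$z'(\psi(\rho))$, where
\[
\psi(\rho)=\lim\rho_{n,m}\ge\limsup f(n)/g(m).
\]
Exchanging the roles of $b$ and $c$ gives $\psi(\rho)\le\liminf f(n)/g(m)$. The map $\psi$ is continuous and
injective and fixes both endpoints. This proves the claim.

Since $f$ and $g$ are bijections of $\Z$ preserving its two ends, as $R\to\infty$ we have
\begin{equation}\label{eq:count}
\#\{n\ge1\mid f(n)\le R\}=R+O(1),\qquad\#\{m\ge1\mid g(m)\le R\}=R+O(1).
\end{equation}
Fix $0<\delta<\rho<\infty$. By the claim and compactness of $[0,\infty]$, for all large $m$ we have
\begin{align*}
f(n)&<\psi(\rho)g(m)\quad\text{whenever }1\le n\le(\rho-\delta)m,\\
f(n)&>\psi(\rho)g(m)\quad\text{whenever }n\ge(\rho+\delta)m.
\end{align*}
(For bounded $n$, the first inequality holds because $g(m)\to\infty$.) Apply the first count in
\eqref{eq:count} with $R=\psi(\rho)g(m)$ and let $\delta\to0$. We get $g(m)/m\to\rho/\psi(\rho)$. By the second
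count this limit must be $1$. So $\psi(\rho)=\rho$.
\end{proof}

Extend $\ell$ and $\ell'$ to the extension graphs using labels, and set
\[
\kappa(u)=\ell'(u')/\ell(u).
\]
This function takes only finitely many values. Write $[u]$ for the linking class of the label of $u$.

\begin{lemma}\label{le:propagate}
For each $u\in\Gamma^e$ and each $v\in[u]$, there is a $w\in\Gamma^e$ with label $v$ such that
$\kappa(w)=\kappa(u)$ and $[w']=[u']$.
\end{lemma}

\begin{proof}
By induction and translation, we may assume that $u$ is a generator $c$ and that $v$ is linked to $c$ through
a common neighbor $b$. Put $w_m=c^mvc^{-m}$. These vertices are adjacent to $b$, and $w_m^+\to c^+$ in $E_b$. So
the midpoints of the quarter circles from $b^+$ to $w_m^+$ converge to the midpoint of the quarter circle from
$b^+$ to $c^+$.

By Theorem E, the images of these midpoints make angles $\arctan(\kappa(w_m)/\kappa(b))$ and
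$\arctan(\kappa(c)/\kappa(b))$ with $\phi(b^+)$ in $X'$. The angle to a pole is continuous on the suspension
$\partial B_{b'}$. Hence $\kappa(w_m)\to\kappa(c)$, and so $\kappa(w_m)=\kappa(c)$ for large $m$.
Finally, $w_m$ and $c$ both lie in $\Gamma_{c^m}$. Graph isomorphisms preserve linking, so $[w_m']=[c']$ by
Theorem B.
\end{proof}

Choose $v\in[u]$ to maximize $\ell$. Lemma \ref{le:propagate} gives
$\kappa(u)\max_{[u]}\ell\le\max_{[u']}\ell'$. The same argument applied to $\phi^{-1}$ gives the opposite
inequality. Therefore
\[
\kappa(u)=\frac{\max_{[u']}\ell'}{\max_{[u]}\ell}.
\]
Let $\sigma:\Gamma\to\Gamma'$ be the isomorphism $\Gamma_1\to\Gamma'_{\Phi(1)}$ of Theorem B, read off on
labels. It takes linking classes to linking classes. By the last formula, $\ell'(\sigma v)/\ell(v)=\kappa(v)$
depends only on $[v]$. If there is one linking class, then $\sigma$ induces a homothety of Salvetti complexes.
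Conversely, a homothety induces a homeomorphism of boundaries. This proves Theorem 2. \qed

\begin{proof}[Proof of Corollary 3]
For any $v$, the graph $\Gamma-\st(v)$ lies in one join factor and contains an edge $\{b,c\}$. By (T1) there
is an $a\in\lk(b)-\st(c)$, and then $a$ and $c$ are linked. For $\lambda>1$, let $\ell_\lambda$ take the value
$\lambda$ at $a$ and the value $1$ elsewhere. If $\partial X(\Gamma,\ell_\lambda)$ and
$\partial X(\Gamma,\ell_\mu)$ are homeomorphic, then Theorem 2 gives
\[
\lambda=\ell_\mu(\sigma a)/\ell_\mu(\sigma c)\in\{\mu,1,1/\mu\},
\]
so $\lambda=\mu$. Theorem 1 applies to each of these boundaries.
\end{proof}

\begin{thebibliography}{KaKl}

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \textit{Metric Spaces of Non-Positive Curvature},
Springer, 1999.

\bibitem[CF]{CF} R. Charney and M. Farber, Random groups arising as graph products,
\textit{Algebr. Geom. Topol.} 12 (2012).

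\bibitem[CK]{CK} C. Croke and B. Kleiner, Spaces with nonpositive curvature and their ideal boundaries,
\textit{Topology} 39 (2000).

\bibitem[CK2]{CK2} C. Croke and B. Kleiner, The geodesic flow of a nonpositively curved graph manifold,
\textit{Geom. Funct. Anal.} 12 (2002).

\bibitem[CS]{CS} K. L. H. Chao and E. Swenson, Tits rigidity of CAT(0) group boundaries, arXiv:1403.3954.

\bibitem[DGP]{DGP} F. Dahmani, V. Guirardel and P. Przytycki, Random groups do not split,
\textit{Math. Ann.} 349 (2011).

\bibitem[HH]{HH} C. Horbez and J. Huang, Integrable measure equivalence rigidity of right-angled Artin
groups via quasi-isometry, arXiv:2309.12147.

\bibitem[HK]{HK} J. Huang and B. Kleiner, Groups quasi-isometric to right-angled Artin groups,
\textit{Duke Math. J.} 167 (2018).

\bibitem[Hu1]{Hu1} J. Huang, Quasi-isometric classification of right-angled Artin groups I: the finite out
case, \textit{Geom. Topol.} 21 (2017).

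\bibitem[Hu2]{Hu2} J. Huang, Commensurability of groups quasi-isometric to RAAGs,
\textit{Invent. Math.} 213 (2018).

\bibitem[KaKl]{KaKl} M. Kapovich and B. Kleiner, Hyperbolic groups with low-dimensional boundary,
\textit{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem[KiKo]{KiKo} S. Kim and T. Koberda, Embedability between right-angled Artin groups,
\textit{Geom. Topol.} 17 (2013).

\bibitem[La]{La} M. Laurence, A generating set for the automorphism group of a graph group,
\textit{J. London Math. Soc.} 52 (1995).

\bibitem[Mo]{Mo} C. Mooney, Generalizing the Croke-Kleiner construction, arXiv:0807.4745.

\bibitem[PS]{PS} P. Papasoglu and E. Swenson, Boundaries and JSJ decompositions of CAT(0)-groups,
\textit{Geom. Funct. Anal.} 19 (2009).

\bibitem[Qi]{Qi} Y. Qing, \textit{Boundary of CAT(0) Groups with Right Angles}, Ph.D. thesis,
Tufts University, 2013.

\bibitem[Ru]{Ru} K. Ruane, CAT(0) groups with specified boundary, \textit{Algebr. Geom. Topol.} 6 (2006).

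\bibitem[Se]{Se} H. Servatius, Automorphisms of graph groups, \textit{J. Algebra} 126 (1989).

\bibitem[Sw]{Sw} E. Swenson, A cut point theorem for CAT(0) groups, \textit{J. Differential Geom.} 53 (1999).

\bibitem[Wi]{Wi} J. Wilson, A CAT(0) group with uncountably many distinct boundaries,
\textit{J. Group Theory} 8 (2005).

\end{thebibliography}

\end{document}
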